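\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\rk}{rk}
\def\E{\mathbb E}\def\T{\mathbb T}\def\Z{\mathbb Z}
\def\bfa{\mathbf a}\def\bfc{\mathbf c}\def\bfn{\mathbf n}
\def\bfp{\mathbf p}\def\bfw{\mathbf w}\def\bfx{\mathbf x}
\def\bfalp{\boldsymbol\alpha}\def\bfbet{\boldsymbol\beta}
\def\calH{\mathcal H}\def\calA{\mathcal A}\def\calZ{\mathcal Z}
\def\grE{\mathfrak E}\def\grM{\mathfrak M}\def\grm{\mathfrak m}\def\grk{\mathfrak k}
\def\eps{\varepsilon}\def\le{\leqslant}\def\ge{\geqslant}
\def\d{\,{\rm d}}

\begin{document}
\title[Diagonal systems beyond the square-root barrier]{Higher order uniformity of Weyl sums: diagonal systems beyond the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}
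\subjclass[2020]{11D72, 11P55, 11L15, 11B30}
\keywords{Diagonal equations, Hasse principle, Hardy--Littlewood method.}

\begin{abstract}
We prove that Weyl sums of any degree $k\ge 3$, taken over integers with a few prime factors of prescribed sizes, exhibit more than square-root cancellation in the integrals attached to systems of two or more diagonal equations. Subject to Hypothesis $K^*$ and a companion estimate, both recently deduced from the weak Bombieri--Lang conjecture, it follows that the Hasse principle holds for every highly non-singular system of $r\ge 2$ diagonal equations of degree $k$ in at least $(2k-c)r$ variables, where $c=c(k)>0$.
\end{abstract}
\maketitle

\section{Introduction}
When the circle method is applied to $r$ diagonal equations of degree $k$ in $s$ variables of size $P$, it seeks a main term of order $P^{s-kr}$. A Weyl sum is typically of size $P^{1/2}$, so an argument that estimates the minor arcs in absolute value cannot be expected to succeed unless $s>2kr$. This is the square-root barrier, and most work on diagonal systems has aimed at reaching it. Br\"udern and Wooley \cite{BWcubic} did so for cubic systems in general position. For quartic systems they exploited the entanglement of the equations to treat pairs in $22$ variables \cite{BWpairs} and triples in $32$ variables \cite{BW}; see also \cite{WZ}. For large $k$, Chow and Dietmann \cite{CD} have shown that $O(k)$ variables suffice in Waring's problem. The barrier has been passed for quadratic forms, and for certain systems with a special structure, such as the pairs of cubic forms in \cite{BWsub}. Our purpose is to show that entanglement allows one to pass it for systems in general position, whatever the degree.

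Let $(a_{ij})\in\Z^{r\times s}$, and let $\mathcal N(P)$ be the number of integral solutions of
\begin{equation}\label{1.1}
\sum_{j=1}^s a_{ij}x_j^k=0\quad(1\le i\le r)
\end{equation}
with $|x_j|\le P$ for all $j$. The matrix $(a_{ij})$ is {\it highly non-singular} if none of its $r\times r$ minors vanishes. Write $e(z)=e^{2\pi iz}$ and $f(\alpha;P)=\sum_{1\le x\le P}e(\alpha x^k)$. Our Diophantine conclusion takes two mean value estimates as its input. The first is Hypothesis $K^*$, which asserts that
\begin{equation}\label{1.2}
\int_0^1|f(\alpha;P)|^{2k}\d\alpha\ll P^{k+\eps}.
\end{equation}
This is best possible, and by classical arguments it settles the range $s>2kr$. The second asserts that, uniformly for sets $\calZ$ of $Z$ integers,
\begin{equation}\label{1.3}
\int_0^1\Bigl|f(\alpha;P)\sum_{n\in\calZ}e(n\alpha)\Bigr|^2\d\alpha\ll P^\eps Z\bigl(P+(PZ)^{2/(k+1)}\bigr).
\end{equation}

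\begin{theorem}\label{thm1}
Let $k\ge3$, and suppose that \eqref{1.2} and \eqref{1.3} hold. Then there is a number $c=c(k)>0$ with the following property. Let $r\ge2$ and $s\ge(2k-c)r$, and let $(a_{ij})\in\Z^{r\times s}$ be highly non-singular. If the system \eqref{1.1} has a non-zero solution in $\mathbb R$ and in every $\mathbb Q_p$, then $\mathcal N(P)\gg P^{s-kr}$.
\end{theorem}

The standing of the two hypotheses has recently changed. Davidson and Wooley \cite{DW} derive Hypothesis $K^*$ from the weak Bombieri--Lang conjecture over $\mathbb Q$, a proof of which has been announced (see the account in \cite[\S1]{HY}). From a counting estimate in \cite{DW}, Huang and Yu \cite{HY} obtain an incidence bound for $k\ge4$, and we check in the appendix that this implies \eqref{1.3}. If these results are granted, then Theorem \ref{thm1} is unconditional for all $k\ge4$. In particular, three quartic equations in general position then require only $24$ variables. We have not verified the announced proof, and therefore retain \eqref{1.2} and \eqref{1.3} as hypotheses. When $k=3$, the bound \eqref{1.3} is a case of \cite[Lemma 2.1]{KW}, and \eqref{1.2} also follows from standard conjectures on Hasse--Weil $L$-functions \cite{HB,Ho}.

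Our value of $c$ is minute. For small $r$ the new case is thus $s=2kr$, while for large $r$ we save a number of variables proportional to $r$. We obtain an asymptotic formula for a weighted count of solutions, but not for $\mathcal N(P)$ itself.

The cancellation that carries us past the barrier requires no hypothesis. Let $\delta_1,\ldots,\delta_m$ be positive numbers with sum at most $1/(20k)$. Let $w(x)$ be the number of tuples $\bfp$ of primes with
\begin{equation}\label{1.4}
P^{\delta_i}<p_i\le P^{2\delta_i}\quad(1\le i\le m)
\end{equation}
for which $p_1\cdots p_m$ divides $x$. Then $w(x)\ll1$ for $1\le x\le P$. We put
$$g(\alpha)=\sum_{1\le x\le P}w(x)e(\alpha x^k),\qquad \Lambda_j=\Lambda_j(\bfalp)=\sum_{i=1}^ra_{ij}\alpha_i,\qquad \T=\mathbb R/\Z .$$

\begin{theorem}\label{thm2}
Let $k\ge3$. One may choose $\delta_1,\ldots,\delta_m$ and $\sigma\in(0,\frac16]$, depending only on $k$, so that the following holds. Let $2\le r\le s\le(2k+1)r$, let $(a_{ij})$ be highly non-singular, and put $b=\lfloor r/2\rfloor$. Then, uniformly for measurable functions $H_j$ on $\T$ with $|H_j|\le1$, one has
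$$\int_{\T^r}g(\Lambda_1)\cdots g(\Lambda_b)H_{b+1}(\Lambda_{b+1})\cdots H_s(\Lambda_s)\d\bfalp\ll P^{(1/2-\sigma)b}.$$
\end{theorem}

Square-root cancellation corresponds to $\sigma=0$. There is no analogue for a single equation, as one sees by testing $g$ against $\overline g/|g|$. Behind Theorem \ref{thm2} lies the fact that $P^{-1/2}g(\alpha)$, {\it as a function of $\alpha$}, is uniform to high order. For a function $U$ on a compact abelian group $\Gamma$, define the cut norm
$$\|U\|_{[n]}=\sup\bigl|\E_{x_1,\ldots,x_n\in\Gamma}\,U(x_1+\cdots+x_n)B_1\cdots B_n\bigr|.$$
Here $\E$ denotes the mean, and the supremum is over measurable functions $B_i$ of $(x_1,\ldots,x_n)$ such that $|B_i|\le1$ and $B_i$ is independent of $x_i$.

\begin{theorem}\label{thm3}
Let $k\ge3$ and $n\ge3$. One may choose $\delta_1,\ldots,\delta_{n-2}$ and $\sigma\in(0,\frac16]$, depending only on $k$ and $n$, so that for every $b\ge1$ the function $g^{\otimes b}(\bfalp)=g(\alpha_1)\cdots g(\alpha_b)$ on $\T^b$ satisfies $\|g^{\otimes b}\|_{[n]}\ll P^{(1/2-\sigma)b}$.
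\end{theorem}

The idea of the proof is as follows. Suppose that $P^{-1/2}g$ correlates with a polynomial phase $D$. The factorisation $x=py$ then forces $D(p^k\alpha)$ to correlate with a translate of $D(q^k\alpha)$ for many primes $p$. This is Vinogradov's bilinear method, in the form used in \cite{BSZ,Ka}, but applied on the Fourier side. It can happen only if the leading term of $D$ is degenerate, and so the degree may be lowered, in the spirit of Peluse and Prendiville \cite{PP}. A power saving requires a substitute for the leading term that costs only polynomial losses. We construct one in \S\S2 and 3, using the Balog--Szemer\'edi--Gowers argument as Gowers \cite{Go} does, and we prove Theorems \ref{thm2} and \ref{thm3} in \S4. The points at which $g$ is much larger than $P^{1/2}$ are treated in \S5 through moments of Fourier coefficients, following the strategy of \cite{BW}. Only there are \eqref{1.2} and \eqref{1.3} used. The circle method occupies \S\S6--8.

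Throughout, $P$ is large in terms of all fixed parameters, and statements involving $\eps$ are asserted for every $\eps>0$. Implicit constants may depend on the fixed parameters, except where we say otherwise.

\section{Stable maps}
Let $b$ and $d$ be natural numbers, and let $N$ be a prime that is large in terms of $k$ and $d$. We regard $G=(\Z/N\Z)^b$ as a ring under coordinatewise operations. Let $K$ be a number with $K\ge1$ and $e^K\ge2\log|G^d|$. {\it In this section and the next, implicit constants depend at most on $k$ and $d$.} Their independence of $b$ is what makes $c$ independent of $r$ in Theorem \ref{thm1}.

A map $\psi:G^d\to G$ is {\it degenerate} if $\psi=\psi_1+\cdots+\psi_d$, where $\psi_i(\bfx)$ is independent of $x_i$. The degenerate maps form a group that contains the constants. For any $\zeta:G^d\to G$, we define the {\it rank} $\rk\zeta$ to be $\log M$, where $M$ is the least size of a family of degenerate maps such that, at each point, $\zeta$ agrees with some member of the family. Plainly $\rk(\zeta\pm\zeta')\le\rk\zeta+\rk\zeta'$. We write $\zeta\sim\zeta'$ when $\rk(\zeta-\zeta')\ll K$.

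For $\bfa\in G^d$, $t\in G$ and $1\le i\le d$, put
$$T_\bfa\zeta(\bfx)=\zeta(\bfx+\bfa),\quad [t]_0\zeta(\bfx)=t\zeta(\bfx),\quad [t]_i\zeta(\bfx)=\zeta(x_1,\ldots,tx_i,\ldots,x_d).$$
These operators are additive in $\zeta$, preserve degeneracy, and do not increase rank. The operators $[t]_i$ $(0\le i\le d)$ commute, and $[t]_i[u]_i=[tu]_i$. We write
$$\zeta^{(t)}(\bfx)=[t]_0[t]_1\cdots[t]_d\,\zeta(\bfx)=t\zeta(t\bfx).$$
We call $\zeta$ {\it $K$-stable} if $\rk(T_\bfa\zeta-\zeta)\le K$ for every $\bfa\in G^d$. All the operators just defined preserve $K$-stability, and a sum or difference of two $K$-stable maps is $2K$-stable.

We shall repeatedly use a {\it covering principle}. If a random subset of $G^d$ contains each point of a set $\mathcal Y$ with probability at least $\rho$, then $\mathcal Y$ is covered by $\lceil e^K/\rho\rceil$ of its realisations. Indeed, the expected number of points missed by that many independent trials is less than $1$.

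\begin{lemma}\label{lem2.1}
If a $K$-stable map $\zeta$ agrees with a degenerate map on a set of density at least $e^{-K}$ in $G^d$, then $\zeta\sim0$.
\end{lemma}

\begin{proof}
Call the set $\mathcal Y$, and cover $G^d$ by $e^{O(K)}$ translates $\mathcal Y-\bfa$. On such a translate $T_\bfa\zeta$ agrees with a degenerate map, while $\zeta-T_\bfa\zeta$ has rank at most $K$.
\end{proof}

\begin{lemma}\label{lem2.2}
Let $\calH\subseteq G^d$ and $\eta:G^d\to G$. Suppose that there are degenerate maps $\psi_\bfa$ $(\bfa\in G^d)$ such that
\begin{equation}\label{2.1}
\bfx\in\calH,\quad\bfx+\bfa\in\calH,\quad\eta(\bfx+\bfa)-\eta(\bfx)=\psi_\bfa(\bfx)
\end{equation}
for a proportion at least $e^{-K}$ of the pairs $(\bfx,\bfa)\in G^d\times G^d$. Then $\eta$ agrees with an $O(K)$-stable map on a set $\calH^*\subseteq\calH$ of density at least $e^{-O(K)}$ in $G^d$.
\end{lemma}

\begin{proof}
Form a bipartite graph on two copies of $G^d$ by joining $\bfx$ on the left to $\bfx+\bfa$ on the right when \eqref{2.1} holds. We use the lemma on paths of length three \cite[Corollary 6.20]{TV}: in a bipartite graph of density $\rho$ with $M$ vertices on each side, there are subsets of the two sides, each of size $\gg\rho M$, such that every vertex of the one is joined to every vertex of the other by $\gg\rho^5M^2$ walks of length three. Let $\calH^*$ be the subset on the left. Then $\calH^*\subseteq\calH$, and any two points of $\calH^*$ are joined by at least $e^{-O(K)}|G^d|^5$ walks of length six.

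Fix $\bfa$, and choose $\bfa_1,\ldots,\bfa_6$ uniformly at random subject to having sum $\bfa$. With $\bfx^j=\bfx+\bfa_1+\cdots+\bfa_j$, the map
$$\bfx\mapsto\sum_{j=1,3,5}\psi_{\bfa_j}(\bfx^{j-1})-\sum_{j=2,4,6}\psi_{-\bfa_j}(\bfx^j)$$
is degenerate. Its value is $\eta(\bfx+\bfa)-\eta(\bfx)$ whenever $\bfx^0,\ldots,\bfx^6$ is a walk starting on the left. By the covering principle, there are therefore $e^{O(K)}$ degenerate maps such that, at every point of $\calH^*\cap(\calH^*-\bfa)$, one of them agrees with $T_\bfa\eta-\eta$.

Now cover $G^d$ by $e^{O(K)}$ translates $\calH^*-\bfc_i$, with $\bfc_1=\mathbf 0$. Put $\eta^*(\bfx)=\eta(\bfx+\bfc_i)$, where $i$ is least with $\bfx+\bfc_i\in\calH^*$. Then $\eta^*=\eta$ on $\calH^*$. Moreover, for every $\bfx$ there are $i$ and $j$ with
$$\eta^*(\bfx+\bfa)-\eta^*(\bfx)=\eta(\bfx+\bfa+\bfc_j)-\eta(\bfx+\bfc_i),$$
both arguments on the right lying in $\calH^*$. On applying the previous paragraph to each of the shifts $\bfa+\bfc_j-\bfc_i$, we see that $\eta^*$ is $O(K)$-stable.
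\end{proof}

A stable map behaves like a multilinear one. We say that $t\in G$ is {\it nearly invertible} if at most $K/\log N$ of its coordinates vanish.

\begin{lemma}\label{lem2.3}
Let $\zeta$ be $K$-stable, and let $0\le i\le d$.

{\rm(a)} For all $t,u\in G$ one has $[t+u]_i\zeta\sim[t]_i\zeta+[u]_i\zeta$.

{\rm(b)} If $t$ is nearly invertible and $[t]_i\zeta\sim0$, then $\zeta\sim0$.
\end{lemma}

\begin{proof}
Part (a) is trivial when $i=0$, and otherwise we may take $i=1$. Write points of $G^d$ as $(x,\bfw)$ with $x\in G$. For each $a\in G$ there is a degenerate map $\psi_a$ such that $\zeta(x+a,\bfw)-\zeta(x,\bfw)=\psi_a(x,\bfw)$ on a set $\mathcal Y_a$ of density at least $e^{-K}$. By Cauchy's inequality, both $(x,\bfw)$ and $(x',\bfw)$ lie in $\mathcal Y_a$ for a proportion at least $e^{-2K}$ of all $(x,a,x',\bfw)$. For these,
\begin{equation}\label{2.2}
\zeta(x+a,\bfw)-\zeta(x,\bfw)-\zeta(x'+a,\bfw)=\psi_a(x,\bfw)-\psi_a(x',\bfw)-\zeta(x',\bfw).
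\end{equation}
Substitute $x=ty+z$ and $a=uy+z'$. By averaging, we may fix $z,z',x'$ so that \eqref{2.2} holds for a proportion at least $e^{-2K}$ of all $(y,\bfw)\in G^d$. The right hand side is a degenerate function of $(y,\bfw)$. Indeed, the summand of $\psi_a$ that omits the first variable cancels, each other summand omits a coordinate of $\bfw$, and $\zeta(x',\bfw)$ omits $y$. The left hand side is $3K$-stable, so has rank $O(K)$ by Lemma \ref{lem2.1}. By stability, it differs from $[t+u]_1\zeta-[t]_1\zeta-[u]_1\zeta$ by a map of rank at most $3K$. This proves (a).

For (b), choose $t'$ so that $u=1-t't$ is supported on the vanishing coordinates of $t$. Then $|uG|\le e^K$. It follows that $\rk[u]_i\zeta\le K$, for this map takes its values in $uG$ when $i=0$, and depends on $x_i$ only through $ux_i$ when $i\ge1$. Hence, by (a), we have $\zeta\sim[t']_i[t]_i\zeta+[u]_i\zeta\sim0$.
\end{proof}

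The next lemma shows that a stable map cannot resemble many of its dilates unless it has small rank.

\begin{lemma}\label{lem2.4}
Put $L=2k(d+1)$. Let $\eta$ be $K$-stable, and let $t_0,t_1,\ldots,t_L\in G$, with $t_1,\ldots,t_L$ nearly invertible. For $I\subseteq\{1,\ldots,L\}$ write $p_I=t_0+\sum_{l\in I}t_l$. If $\eta^{(p_I^k)}\sim\eta^{(t_0^k)}$ for all $I$, then $\eta\sim0$.
\end{lemma}

\begin{proof}
Put $h=k(d+1)$. Let $\pi_1(t),\ldots,\pi_h(t)$ list the operators $[t]_0,\ldots,[t]_d$, each $k$ times, so that $\eta^{(t^k)}=\pi_1(t)\cdots\pi_h(t)\eta$. Put $\zeta_\emptyset=\eta$, and for $J\subseteq\{1,\ldots,L\}$ with $1\le|J|\le h$ define
$$\zeta_J=\sum_{l\in J}\pi_{|J|}(t_l)\zeta_{J\setminus\{l\}}.$$
These maps are $O(K)$-stable. We show by downward induction on $j$ that $\zeta_J\sim0$ whenever $|J|=j$. The case $j=0$ is the lemma.

By Lemma \ref{lem2.3}(a), one has
$$\eta^{(p_I^k)}\sim\sum_{l_1,\ldots,l_h\in I\cup\{0\}}\pi_1(t_{l_1})\cdots\pi_h(t_{l_h})\eta.$$
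When $|J|=h$, multiply by $(-1)^{h-|I|}$ and sum over $I\subseteq J$. The left hand side then has rank $O(K)$, by hypothesis. On the right, only those terms survive in which $l_1,\ldots,l_h$ enumerate $J$, and their sum is $\zeta_J$. This settles the case $j=h$.

Suppose the claim known for some $j$ with $1\le j\le h$. Let $u_I$ be the product of the $t_l$ with $1\le l\le L$ and $l\notin I$, and for $|I|=j-1$ put $\xi_I=\pi_j(u_I)\zeta_I$. Then, whenever $|J|=j$,
\begin{equation}\label{2.3}
\sum_{l\in J}\xi_{J\setminus\{l\}}=\pi_j(u_J)\zeta_J\sim0.
\end{equation}
The matrix $W_j$ of this system has rows indexed by $j$-sets and columns by $(j-1)$-sets. It has full column rank (compare \cite{Got}), because
$$W_j^TW_j=W_{j-1}W_{j-1}^T+(L-2j+2)\,{\rm Id}$$
is positive definite; here the first term on the right is absent when $j=1$. Hence there is a natural number $M\ll1$ such that each $M\xi_I$ is an integral combination, with bounded coefficients, of the sums \eqref{2.3}. Since $M$ is invertible modulo $N$, we find that $\xi_I\sim0$. Repeated use of Lemma \ref{lem2.3}(b) now gives $\zeta_I\sim0$.
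\end{proof}

\section{Functions with a symbol}
We retain the conventions of \S2, and write $e_N(z)=e(z/N)$. Norms $\|\cdot\|_p$ refer to probability measure. We say that $D:G\to\mathbb C$ has {\it symbol} $\eta:G^d\to G$ on the set $\calH\subseteq G^d$ if
\begin{equation}\label{3.1}
D(z)=\E_{x_0+x_1+\cdots+x_d=z}\;e_N(\eta(\bfx)\cdot x_0)B_0(\bfx)\prod_{i=1}^dB_i(x_0,\bfx).
\end{equation}
Here $\bfx=(x_1,\ldots,x_d)$, each $B_i$ is bounded by $1$ and independent of $x_i$, and $B_0$ vanishes outside $\calH$. In these circumstances $|D|\le1$. A change of variables shows that, for $a\in G$ and any unit $t$, the function $D(tz+a)$ has symbol $\eta^{(t)}$ on $t^{-1}\calH$.

\begin{lemma}\label{lem3.1}
Let $D$ and $D'$ have symbols $\eta$ and $\eta'$ on $\calH$ and $\calH'$, and suppose that $|\E D\overline{D'}|\ge\rho$. Then there are degenerate maps $\psi_\bfa$ such that
$$\bfx\in\calH,\quad\bfx+\bfa\in\calH',\quad\eta'(\bfx+\bfa)-\eta(\bfx)=\psi_\bfa(\bfx)$$
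for a proportion at least $\rho^{2^d}$ of the pairs $(\bfx,\bfa)$.
\end{lemma}

\begin{proof}
Insert \eqref{3.1}, and write the variables belonging to $D'$ as $\bfx+\bfa$ and $x_0-a_1-\cdots-a_d$. With $\zeta_\bfa=T_\bfa\eta'-\eta$, we obtain $\E D\overline{D'}=\E_\bfa S_\bfa$, where
$$S_\bfa=\E_{x_0,\bfx}\;e_N(-\zeta_\bfa(\bfx)\cdot x_0)C_0(\bfx)\prod_{i=1}^dC_i(x_0,\bfx).$$
Each $C_i$ is bounded by $1$ and independent of $x_i$, and $C_0$ is supported on $\calH\cap(\calH'-\bfa)$. We apply Cauchy's inequality $d$ times, duplicating $x_i$ in order to remove $C_i$, and then average over $x_0$. This shows that $|S_\bfa|^{2^d}$ is at most the proportion of pairs $(\bfx^0,\bfx^1)$ with $C_0(\bfx^0)\ne0$ and
$$\sum_{\omega\in\{0,1\}^d}(-1)^{\omega_1+\cdots+\omega_d}\zeta_\bfa(x_1^{\omega_1},\ldots,x_d^{\omega_d})=0.$$
Fix the most popular $\bfx^1$. The last equation then takes the form $\zeta_\bfa(\bfx^0)=\psi_\bfa(\bfx^0)$ with $\psi_\bfa$ degenerate. Since $\E_\bfa|S_\bfa|^{2^d}\ge\rho^{2^d}$, the lemma follows.
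\end{proof}

We next extract a stable symbol from a large cut norm. The function concerned is not assumed to be bounded, and the truncation by which we cope with this is modelled on the densification of Conlon, Fox and Zhao \cite{CFZ}.

\begin{lemma}\label{lem3.2}
Let $U:G\to\mathbb C$ satisfy $\|U\|_4\le1$ and $\|U\|_{[d+2]}\ge e^{-K}$. Then there is an $O(K)$-stable map $\eta$, and a function $D$ with symbol $\eta$, such that
$$|\E UD|\ge e^{-O(K)}\quad\text{and}\quad\|U\|_{[d+1]}\ge e^{-O(K)-\rk\eta}.$$
\end{lemma}

\begin{proof}
Name the $d+2$ variables $y,y',x_1,\ldots,x_d$. Then, with $\rho=e^{-K}$,
\begin{equation}\label{3.2}
\bigl|\E\,U(y+y'+x_1+\cdots+x_d)AA'B_1\cdots B_d\bigr|\ge\rho,
\end{equation}
where the weights $A,A',B_i$ are bounded by $1$ and omit $y,y',x_i$ respectively. We first arrange, at the cost of reducing $\rho$ to $e^{-O(K)}$, that each $B_i$ depends on $y$ and $y'$ only through $y+y'$.

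Fix $i$. Let $V$ be the mean over $x_i$ of the product in \eqref{3.2}, with the factor $B_i$ deleted. Then $\|V\|_2\ge\rho$. Let $U^\flat$ equal $U$ where $|U|\le2/\rho$, and $0$ elsewhere, and define $V^\flat$ like $V$ but with $U^\flat$ in place of $U$. Since $\|U\|_4\le1$, we have $\|V-V^\flat\|_2\le\|U-U^\flat\|_2\le\rho/2$. Hence $|\E V\overline{V^\flat}|\ge\rho^2/2$. Expand this mean, and fix the copy of $x_i$ occurring in $V^\flat$ at its most favourable value. We take $\frac12\rho\overline{U^\flat}$ as the new $B_i$, and absorb the conjugate copy of every other weight into the original. This restores \eqref{3.2} with $\rho^3/4$ in place of $\rho$. The new $B_i$ has the desired property, and any $B_j$ that had it keeps it. We do this for $i=1,\ldots,d$ in turn.

By Fourier inversion and Parseval's identity, any function $F$ on $G$ satisfies
\begin{equation}\label{3.3}
\|F\|_{[2]}\le\max_{\xi\in G}|\E_xF(x)e_N(\xi\cdot x)|.
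\end{equation}
We apply this to the mean over $y$ and $y'$, for each fixed $\bfx$. It provides a map $\eta_0$ for which the quantity
$$\Theta(\bfx)=\E_{x_0}U(x_0+x_1+\cdots+x_d)e_N(\eta_0(\bfx)\cdot x_0)\prod_{i=1}^dB_i(x_0,\bfx)$$
satisfies $\E|\Theta|\ge\rho$. As $|\Theta|\le\|U\|_1\le1$, the set $\calH$ on which $|\Theta|\ge\rho/2$ has density at least $\rho/2$. For any $\mathcal Y\subseteq\calH$, define $D_{\mathcal Y}$ by \eqref{3.1}, with symbol $\eta_0$, taking $B_0=\overline\Theta/|\Theta|$ on $\mathcal Y$ and $B_0=0$ elsewhere. Then
\begin{equation}\label{3.4}
\E UD_{\mathcal Y}\ge\tfrac12\rho|\mathcal Y|/|G^d|.
\end{equation}
In particular $\E|D_\calH|^2\ge e^{-O(K)}$. By Lemmata \ref{lem3.1} and \ref{lem2.2}, the map $\eta_0$ agrees with an $O(K)$-stable map $\eta$ on a set $\calH^*\subseteq\calH$ of density at least $e^{-O(K)}$. The function $D=D_{\calH^*}$ has symbol $\eta$, and \eqref{3.4} gives the first conclusion.

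Next, $\eta$ agrees with a degenerate map $\psi_1+\cdots+\psi_d$ on a set $\mathcal Y\subseteq\calH^*$ with $|\mathcal Y|\ge e^{-\rk\eta}|\calH^*|$. On absorbing $e_N(\psi_i\cdot x_0)$ into $B_i$, we see that $|\E UD_{\mathcal Y}|\le\|U\|_{[d+1]}$. The second conclusion now also follows from \eqref{3.4}.
\end{proof}

\section{The uniformity of Weyl sums}
In this section we prove Theorems \ref{thm2} and \ref{thm3}. We begin with a variant of Szemer\'edi's cube lemma.

\begin{lemma}\label{lem4.1}
Let $0<\gamma<1$, let $X_1,\ldots,X_b\ge R\ge1$ be integers with product $X$, and let $\calA$ be a set of $\rho X$ integer points in $\prod_i[1,X_i]$. Suppose that $(2^{-b-1}\rho)^{2^L}\ge R^{-\gamma b}$. Then there are $t_0,\ldots,t_L\in\Z^b$ such that $t_0+\sum_{l\in I}t_l\in\calA$ for all $I\subseteq\{1,\ldots,L\}$, and each of $t_1,\ldots,t_L$ has at most $\gamma b$ zero coordinates.
\end{lemma}

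\begin{proof}
At most $2^bR^{-\gamma b}X|\calA|\le\frac12|\calA|^2$ ordered pairs of points of $\calA$ agree in more than $\gamma b$ coordinates. The remaining pairs have at most $2^bX$ distinct differences. One of these differences, say $t$, therefore satisfies $|\calA\cap(\calA-t)|=\rho'X$ with $2^{-b-1}\rho'\ge(2^{-b-1}\rho)^2$. Replace $\calA$ by $\calA\cap(\calA-t)$, and repeat until $L$ differences have been found.
\end{proof}

Fix a prime $N$ with $P^{k+1}<N\le2P^{k+1}$, and put $Y=\max\{P^{1/2},\|g\|_4\}$. By orthogonality and Hua's lemma \cite[Lemma 2.5]{Va}, we have $Y\ll P^{1/2+\eps}$. On $G=(\Z/N\Z)^b$, define $U_b(z)=Y^{-b}g^{\otimes b}(z/N)$. Since $N>2P^k$, orthogonality gives $\|U_b\|_4\le1$.

\begin{lemma}\label{lem4.2}
Let $d\ge1$ and $0<\delta<1$. There are numbers $C=C(k,d)>0$ and $\tau=\tau(k,d,\delta)\in(0,\frac13]$ with the following property. If $\delta$ is one of $\delta_1,\ldots,\delta_m$, if $b\ge1$ and $P$ is large, and if $\|U_b\|_{[d+2]}\ge P^{-\tau b}$, then $\|U_b\|_{[d+1]}\ge P^{-C\delta b}$.
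\end{lemma}

\begin{proof}
Apply Lemma \ref{lem3.2} with $K=\tau b\log P$. There is a number $C_1=C_1(k,d)\ge1$ such that, with $\kappa=P^{-C_1\tau b}$, we obtain a $\log(1/\kappa)$-stable map $\eta$ and a function $D$ with symbol $\eta$ satisfying
\begin{equation}\label{4.1}
|\E U_bD|\ge\kappa\quad\text{and}\quad\|U_b\|_{[d+1]}\ge\kappa e^{-\rk\eta}.
\end{equation}
We take
$$R=P^\delta,\quad L=2k(d+1),\quad\gamma=\delta/(k+2),\quad\tau=\gamma\delta/(3\cdot2^LC_1),$$
so that $(\kappa^3)^{2^L}=R^{-\gamma b}$. It suffices to show that $\rk\eta\ll_{k,d}b\log R$.

In what follows $p,q,y,n$ are $b$-tuples of natural numbers, and products and inequalities are read coordinatewise. Put $\widehat D(\xi)=\E_zD(z)e_N(\xi\cdot z)$. On separating the prime in $(R,R^2]$ in the definition of $w$, we find that
$$Y^b\,\E U_bD=\sum_yw'(y)\sum_{p:\;py\le P}\widehat D(p^ky^k),$$
where $p$ runs over $b$-tuples of primes in $(R,R^2]$, and $w'(y)\ll1$. Split the range of $p$ into $O((\log P)^b)$ boxes $\prod_i(X_i/2,X_i]$, in which the $X_i$ are powers of $2$ with $R\le X_i\le2R^2$. From now on we restrict $p$ and $q$ to tuples of primes in the box making the largest contribution, and write $X=X_1\cdots X_b$. Define $v_p\in\ell^2(\mathbb N^b)$ by putting $v_p(n)=\widehat D(p^kn)$ when $p^kn\le P^k$, and $v_p(n)=0$ otherwise. There are $O(P^b/X)$ relevant values of $y$. Thus \eqref{4.1} and Cauchy's inequality give
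\begin{equation}\label{4.2}
\sum_{p,q}|\langle v_p,v_q\rangle|\ge\Bigl\|\sum_pv_p\Bigr\|^2\gg\kappa^2X(\log P)^{-2b}.
\end{equation}
A natural number not exceeding $P^k$ has $O(1)$ prime factors larger than $R$. Hence, by Parseval's identity,
\begin{equation}\label{4.3}
\sum_p\|v_p\|^2\ll\sum_{\xi\in G}|\widehat D(\xi)|^2\le1.
\end{equation}

Say that $p$ and $q$ are {\it linked} if $|\langle v_p,v_q\rangle|\ge X^{-2}$. The unlinked pairs contribute at most $1$ to the left hand side of \eqref{4.2}. For the linked pairs we use the bound $2|\langle v_p,v_q\rangle|\le\|v_p\|^2+\|v_q\|^2$ together with \eqref{4.3}. It follows that there is some $q$ for which the set $\calA$ of those $p$ linked to $q$ satisfies
$$|\calA|\gg\kappa^2X(\log P)^{-2b},\quad\text{whence}\quad|\calA|\ge2^{b+1}\kappa^3X.$$

Let $p\in\calA$. The inner product $\langle v_p,v_q\rangle$ is a sum over a box in $G$, and the indicator function of a box has Fourier coefficients of total mass $O((\log N)^b)$. Hence there is some $a\in G$ with
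$$X^{-3}\le\Bigl|\sum_{n\in G}\widehat D(p^kn)\overline{\widehat D(q^kn)}e_N(a\cdot n)\Bigr|=\bigl|\E_zD(q^kz)\overline{D(p^kz+q^{-k}a)}\bigr|.$$
We now invoke \S\S2 and 3 with $K=b\log R$, noting that $\eta$ is $K$-stable and $X\le e^{3K}$. The two functions on the right have symbols $\eta^{(q^k)}$ and $\eta^{(p^k)}$. By Lemma \ref{lem3.1}, there is some $\bfa$ for which $T_\bfa\eta^{(p^k)}-\eta^{(q^k)}$ agrees with a degenerate map on a set of density at least $e^{-9\cdot2^dK}$. Lemma \ref{lem2.1} and stability then show that
$$\eta^{(p^k)}\sim\eta^{(q^k)}\quad(p\in\calA).$$
Finally, apply Lemma \ref{lem4.1} to $\calA$. Since $\gamma b\log N\le K$ and $X_i<N$, the resulting $t_1,\ldots,t_L$ are nearly invertible in $G$. Lemma \ref{lem2.4} now gives $\rk\eta\ll_{k,d}K$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Put $\sigma_2=\frac13$, and for $d=1,\ldots,n-2$ define successively
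$$\delta_d=\min\{\sigma_{d+1}/C(k,d),\,1/(20kn)\},\qquad\sigma_{d+2}=\tau(k,d,\delta_d).$$
By \eqref{3.3} we have $\|U_b\|_{[2]}\ll P^{-b/2}$, so that $\|U_b\|_{[2]}<P^{-\sigma_2b}$. Lemma \ref{lem4.2} and induction now give $\|U_b\|_{[n]}<P^{-\sigma_nb}$. With $\sigma=\sigma_n/2$, it follows that
\begin{equation}\label{4.4}
Y^b\|U_b\|_{[n]}\ll P^{(1/2-\sigma)b}\quad(b\ge1).
\end{equation}

To pass to $\T^b$, write the variables in the cut norm as $x_i=z_i/N+\theta_i$, with $z_i\in G$ and $\theta_i\in[0,1/N)^b$, and fix the $\theta_i$. Since $g'\ll P^{k+1}$, deleting the $\theta_i$ changes each of the $b$ factors $g$ by $O(1)$. Expand the product accordingly. In a term with $b'$ main factors, fix the other $b-b'$ coordinates of every $z_i$, and apply \eqref{4.4} with $b'$ in place of $b$ if $b'\ge1$. Each term is then seen to be $O(P^{(1/2-\sigma)b})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
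We apply Theorem \ref{thm3} with $n=4k+2$, using the change of variables familiar from the generalised von Neumann theorem \cite{GT}. Since $s\le(2k+1)r$, we may partition $\{b+1,\ldots,s\}$ into sets $J_1,\ldots,J_n$, possibly empty, each of size at most $r-b$. The forms $\Lambda_1,\ldots,\Lambda_b$ and $\Lambda_j$ $(j\in J_i)$ are linearly independent. Hence there are a natural number $M$ and matrices $M_i\in\Z^{r\times b}$ such that, identically in $x$,
$$(\Lambda_1(M_ix),\ldots,\Lambda_b(M_ix))=Mx,\qquad\Lambda_j(M_ix)=0\quad(j\in J_i).$$
Replace $\bfalp$ by $\bfalp+M_1x_1+\cdots+M_nx_n$ in the integral, and average over $x_i\in\T^b$. For fixed $\bfalp$, the factors $g$ become a translate of $g^{\otimes b}$ evaluated at $M(x_1+\cdots+x_n)$, while the product of the $H_j$ with $j\in J_i$ is independent of $x_i$. Write $x_i=(y_i+z_i)/M$, with $y_i\in[0,1)^b$ and $z_i\in\{0,\ldots,M-1\}^b$. For fixed $\bfalp$ and $z_i$, the mean over the $y_i$ is at most $\|g^{\otimes b}\|_{[n]}$ in modulus, because the cut norm is invariant under translation. The theorem follows.
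\end{proof}

\section{Large values and their Fourier coefficients}
From now on we assume the hypotheses of Theorem \ref{thm1}. We take $g$ and $\sigma$ from Theorem \ref{thm2}, and put
$$\theta=\sigma/3,\qquad c=\theta/(12k),\qquad b=\lfloor r/2\rfloor,\qquad\ell=r+b.$$
Note that $r/3\le b\le r/2$ and $\ell\le s$. For $0\le\lambda<1$, let $\grE(\lambda)$ be the set of $\alpha\in\T$ with $|g(\alpha)|\ge P^{1-\lambda/2}$, and put $\grE(1)=\T$. Write
$$\chi_\lambda(n)=\int_{\grE(\lambda)}e(-n\alpha)\d\alpha\quad\text{and}\quad\varphi(\lambda)=\min\{\lambda/2,\,1-\lambda\}.$$
Hypothesis $K^*$ alone would give the next lemma without the term $\varphi(\lambda)$. This term expresses the fact that $\grE(\lambda)$ does not resemble a group.

\begin{lemma}\label{lem5.1}
For fixed $u\ge3$, and uniformly for $0\le\lambda\le1$, one has
$$\sum_{n\in\Z}|\chi_\lambda(n)|^u\ll P^{k(\lambda-1)(u-1)-\varphi(\lambda)+\eps}.$$
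\end{lemma}

\begin{proof}
The case $\lambda=1$ is trivial, so let $\lambda<1$ and put $V=P^{k(\lambda-1)}$. By orthogonality, \eqref{1.2} holds with $g$ in place of $f$. Hence $\grE(\lambda)$ has measure $O(VP^\eps)$, and so
$$\chi_\lambda(n)\ll VP^\eps\quad\text{and}\quad\sum_n|\chi_\lambda(n)|^2\ll VP^\eps.$$
It therefore suffices to treat $u=3$, and we may discard those $n$ with $|\chi_\lambda(n)|\le V/P$. For $P^{-1}\le T\ll P^\eps$, let $\calZ$ be the set of $n$ with $TV<|\chi_\lambda(n)|\le2TV$, and let $Z$ be its cardinality. Then $Z\ll P^\eps T^{-2}V^{-1}$. For suitable unimodular $\omega_n$, the sum $\Phi(\alpha)=\sum_{n\in\calZ}\omega_ne(-n\alpha)$ satisfies
$$TVZ\le\int_{\grE(\lambda)}\Phi\d\alpha\ll P^{\lambda/2-1+\eps}V^{1/2}\Bigl(\int_0^1|g\Phi|^2\d\alpha\Bigr)^{1/2}.$$
By orthogonality, the last integral obeys the bound \eqref{1.3}. Thus
$$T^2VZ\ll P^{\lambda-2+\eps}\bigl(P+(PZ)^{2/(k+1)}\bigr)\ll P^{2\eps}\bigl(P^{\lambda-1}+T^{-4/(k+1)}P^{-\lambda(k-1)/(k+1)}\bigr).$$
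Since $k\ge3$ and $T\ll P^\eps$, we infer that $(TV)^3Z\ll V^2P^{\eps-\varphi(\lambda)}$. A dyadic summation over $T$ completes the proof.
\end{proof}

\begin{lemma}\label{lem5.2}
Let $J$ be a set of $\ell$ indices, and let $0\le\lambda_j\le1$ for $j\in J$. Then the set of $\bfalp\in\T^r$ with $\Lambda_j\in\grE(\lambda_j)$ for all $j\in J$ has measure
$$\ll P^{\eps-kr}\prod_{j\in J}P^{(kr\lambda_j-b\varphi(\lambda_j))/\ell}.$$
\end{lemma}

\begin{proof}
The Fej\'er means of the indicator functions converge boundedly almost everywhere. Hence the measure is at most $\sum_\bfn\prod_{j\in J}|\chi_{\lambda_j}(n_j)|$, where the sum is over integer vectors with $\sum_{j\in J}n_j\Lambda_j=0$ identically. As any $r$ of the forms are independent, any $b$ coordinates of $\bfn$ determine the rest. Arrange $J$ in a cycle, and let $I$ run over its $\ell$ arcs of length $b$. Each index lies in $b$ arcs, so H\"older's inequality bounds our sum by
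$$\prod_I\Bigl(\sum_\bfn\prod_{j\in I}|\chi_{\lambda_j}(n_j)|^{\ell/b}\Bigr)^{1/\ell}\le\prod_{j\in J}\Bigl(\sum_{n\in\Z}|\chi_{\lambda_j}(n)|^{\ell/b}\Bigr)^{b/\ell}.$$
Now apply Lemma \ref{lem5.1} with $u=\ell/b$.
\end{proof}

\section{Preparations for the circle method}
A non-zero solution of \eqref{1.1} over $\mathbb R$ or $\mathbb Q_p$ has more than $r$ non-zero coordinates, and so is non-singular. By the implicit function theorem there is a real solution with no zero coordinate. After changing signs of variables and rescaling, we may suppose that it lies in $(0,1)^s$. Put $F(\bfalp)=g(\Lambda_1)\cdots g(\Lambda_s)$. Since $0\le w(x)\ll1$, orthogonality gives
\begin{equation}\label{6.1}
\mathcal N(P)\gg\int_{\T^r}F(\bfalp)\d\bfalp.
\end{equation}

For a tuple $\bfp$ satisfying \eqref{1.4}, write $u=p_1\cdots p_m$. Then $u\le P^{1/(10k)}$ and $g(\alpha)=\sum_\bfp f(u^k\alpha;P/u)$. By Mertens' theorem, the sum $\varrho=\sum_\bfp1/u$ tends to $(\log2)^m$ as $P\to\infty$. In particular $|g(\alpha)|\le P$. Put
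$$S(q,a)=q^{-1}\sum_{x=1}^qe(ax^k/q)\quad\text{and}\quad v(\beta)=\int_0^1e(\beta\xi^k)\d\xi.$$
By \cite[Theorems 4.2 and 7.3]{Va}, we have
\begin{equation}\label{6.2}
S(q,a)\ll((q,a)/q)^{1/k}\quad\text{and}\quad v(\beta)\ll(1+|\beta|)^{-1/k}.
\end{equation}
For $\alpha=a/q+\beta$, the sum $f(u^k\alpha;P/u)$ differs from $(P/u)S(q,au^k)v(P^k\beta)$ by $O(q(1+P^k|\beta|))$; see \cite[Theorem 7.2]{Va}. Hence, whenever $q(1+P^k|\beta|)\ll P^{1/3}$,
\begin{equation}\label{6.3}
g(a/q+\beta)=Pv(P^k\beta)\sum_\bfp u^{-1}S(q,au^k)+O(P^{1/2}).
\end{equation}
Note that $S(q,au^k)=S(q,a)$ when $(u,q)=1$.

Let $\delta_0=\min_i\delta_i$. Fix $\nu$ with $0<\nu<2^{-k}/10$, so small that $Q=P^{2kr\nu}$ satisfies $Q\le P^{\delta_0}$ and $Q^{2r+1}\le P^{1/4}$. Let $\grM\subseteq\T^r$ be the union of the disjoint boxes
$$|\alpha_i-a_i/q|\le QP^{-k}\quad(1\le i\le r),$$
with $1\le a_i\le q\le Q$ and $(q,a_1,\ldots,a_r)=1$. Its measure is $O(P^{1/4-kr})$. Put $\grm=\T^r\setminus\grM$.

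\begin{lemma}\label{lem6.1}
If $\bfalp\in\grm$, then $|g(\Lambda_j)|<P^{1-\nu}$ for some $j$.
\end{lemma}

\begin{proof}
Suppose that $|g(\alpha)|\ge P^{1-\nu}$. Then $|f(u^k\alpha;P/u)|\ge P^{1-\nu}/u$ for some $\bfp$. By Dirichlet's theorem there are coprime $a_0,q_0$ with $1\le q_0\le(P/u)^kP^{-1/10}$ and $|q_0u^k\alpha-a_0|\le P^{1/10}(P/u)^{-k}$. Weyl's inequality \cite[Lemma 2.4]{Va} forces $q_0\le P^{1/10}$. Thus $\alpha=a/q+\beta$ with $(a,q)=1$, $q\le P^{1/5}$ and $P^k|\beta|\le P^{1/10}$. The tuples $\bfp$ with $(u,q)>1$ contribute $O(P^{1-\delta_0})$ to \eqref{6.3}. Since $\nu<\delta_0$, it follows from \eqref{6.2} that $q(1+P^k|\beta|)\ll P^{k\nu}$.

If this applies to each of $\Lambda_1,\ldots,\Lambda_r$, then by Cramer's rule $\bfalp$ is within $O(P^{k\nu-k})$ of a rational point with denominator $O(P^{kr\nu})$. Hence $\bfalp\in\grM$.
\end{proof}

\section{The minor arcs}
Let $\lambda(\alpha)$ be the least positive multiple $\lambda$ of $1/\lceil\log P\rceil$ for which $\alpha\in\grE(\lambda)$. This takes $O(\log P)$ values, all in $(0,1]$, and
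\begin{equation}\label{7.1}
|g(\alpha)|\le2P^{1-\lambda(\alpha)/2}.
\end{equation}
We write $\lambda_j=\lambda(\Lambda_j)$, and let $\grk$ be the set of $\bfalp\in\T^r$ for which
$$\sum_{j=b+1}^s(1-\lambda_j)\le\theta r.$$
This set is the source of the square-root barrier. Its definition places no condition on $\Lambda_1,\ldots,\Lambda_b$, and so Theorem \ref{thm2} is applicable to it.

\begin{lemma}\label{lem7.1}
One has $\displaystyle\int_{\grm\cap\grk}F(\bfalp)\d\bfalp\ll P^{s-kr-c}$.
\end{lemma}

\begin{proof}
By \eqref{7.1}, we have $F\ll P^{b+(s-b+\theta r)/2}\le P^{s-1}$ on $\grk$. The integral over $\grM\cap\grk$ is thus $O(P^{s-kr-3/4})$, and it suffices to bound the integral over $\grk$. Split $\grk$ according to the values of $\lambda_{b+1},\ldots,\lambda_s$. For each choice of these, let $H_j(\alpha)$ equal $\frac12P^{\lambda_j/2-1}g(\alpha)$ when $\lambda(\alpha)=\lambda_j$, and $0$ otherwise. When $s\le(2k+1)r$, Theorem \ref{thm2} gives
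$$\int_\grk F\d\bfalp\ll P^{s/2+\theta r/2-\sigma b+\eps}\le P^{s/2-\theta r/2+\eps}\le P^{s-kr-(\theta-c)r/2+\eps}.$$
When $s>(2k+1)r$, we use instead the bound $\int|g(\Lambda_1)\cdots g(\Lambda_b)|\d\bfalp\ll P^{b/2}$. The integral is then $O(P^{s/2+\theta r/2})$, which is $O(P^{s-kr-(1-\theta)r/2})$. Either estimate suffices.
\end{proof}

\begin{lemma}\label{lem7.2}
One has $\displaystyle\int_{\grm\setminus\grk}|F(\bfalp)|\d\bfalp\ll P^{s-kr-c\nu}$.
\end{lemma}

\begin{proof}
Fix values of $\lambda_1,\ldots,\lambda_s$ that occur on $\grm\setminus\grk$, and relabel the forms so that $\lambda_1\le\cdots\le\lambda_s$. By Lemma \ref{lem6.1} and the definition of $\grk$, we have
\begin{equation}\label{7.2}
\lambda_s>2\nu\quad\text{and}\quad\sum_{j=1}^s(1-\lambda_j)>\theta r.
\end{equation}
By \eqref{7.1} and Lemma \ref{lem5.2}, the corresponding part of the integral is $O(P^{s-kr+\Xi+\eps})$, where
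$$\Xi=\sum_{j\le\ell}\Psi(\lambda_j)-\frac12\sum_{j>\ell}\lambda_j\quad\text{and}\quad\Psi(\lambda)=\frac{kr\lambda-b\varphi(\lambda)}{\ell}-\frac\lambda2.$$
Since $r/\ell\ge\frac23$ and $b/\ell\le\frac13$, the piecewise linear function $\Psi$ has slope greater than $\frac12$ throughout. Hence, with $\lambda=\lambda_\ell$,
\begin{equation}\label{7.3}
\Xi\le(kr-s/2)\lambda-b\varphi(\lambda)-\frac12\sum_{j=1}^s|\lambda_j-\lambda|.
\end{equation}

If $\lambda\le1-3c$, then $\varphi(\lambda)\ge3c\lambda$, so that $b\varphi(\lambda)\ge cr\lambda$. Also $kr-s/2\le cr/2$. Thus
$$\Xi\le-\tfrac12cr\lambda-\tfrac12(\lambda_s-\lambda)\le-c\lambda_s.$$
If $\lambda>1-3c$, we note from \eqref{7.2} that the sum in \eqref{7.3} exceeds $\theta r-s(1-\lambda)$. Since $s\ge(2k-c)r$ and $\theta=12kc$, it follows that
$$\Xi\le kr\lambda-s(\lambda-\tfrac12)-\tfrac12\theta r\le r\bigl(k(1-\lambda)+\tfrac12c-\tfrac12\theta\bigr)\le-c.$$
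In both cases $\Xi\le-2c\nu$. There are $O((\log P)^s)$ choices for the $\lambda_j$, and the lemma follows.
\end{proof}

\section{The major arcs}
Every $u$ in \eqref{6.3} is coprime to every $q\le Q$. On integrating over $\grM$, we therefore obtain
\begin{equation}\label{8.1}
\int_\grM F(\bfalp)\d\bfalp=\varrho^s\mathfrak S(Q)\mathfrak J(Q)P^{s-kr}+O(P^{s-kr-1/4}),
\end{equation}
where
$$\mathfrak S(Q)=\sum_{q\le Q}\sum_{\substack{\bfa\bmod q\\(q,\bfa)=1}}\prod_{j=1}^sS(q,\Lambda_j(\bfa))\quad\text{and}\quad\mathfrak J(Q)=\int_{[-Q,Q]^r}\prod_{j=1}^sv(\Lambda_j(\bfbet))\d\bfbet.$$

Suppose that $(q,\bfa)=1$. A prime power that divides $q$ and $r$ of the numbers $\Lambda_j(\bfa)$ must divide the corresponding minor of $(a_{ij})$. Hence $\prod_j(q,\Lambda_j(\bfa))\ll q^{r-1}$. Similarly, all but at most $r-1$ of the forms satisfy $|\Lambda_j(\bfbet)|\gg|\bfbet|$. Put $\omega=(s-r+1)/k$. By \eqref{6.2}, the $q$th term of the series is $O(q^{r-\omega})$, and the integrand is $O((1+|\bfbet|)^{-\omega})$. Since $(k-1-c)r>k-1$, we have $\omega>r+1$. Thus the series and the integral converge absolutely as $Q\to\infty$, to limits $\mathfrak S$ and $\mathfrak J$, with errors $O(Q^{r+1-\omega})$.

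Given absolute convergence, the classical arguments of \cite[Lemmata 30 and 31]{DL} show that $\mathfrak S>0$ when \eqref{1.1} has a non-singular solution in every $\mathbb Q_p$, and that $\mathfrak J>0$ when it has a non-singular solution in $(0,1)^s$. Both conditions were secured in \S6. On combining \eqref{8.1} with Lemmata \ref{lem7.1} and \ref{lem7.2}, we conclude that for some $\nu'>0$ one has
$$\int_{\T^r}F(\bfalp)\d\bfalp=\varrho^s\mathfrak S\mathfrak JP^{s-kr}+O(P^{s-kr-\nu'}).$$
Since $\varrho\gg1$, Theorem \ref{thm1} now follows from \eqref{6.1}.

\section{Appendix: the second hypothesis}
For $k\ge4$, Huang and Yu \cite[Proposition 2.2]{HY} deduce the following from \cite{DW}; we have summed their estimate over dyadic ranges. If $\mathcal Y$ and $\calZ$ are sets of $Y$ and $Z$ integers, then the number of solutions of $y-z=x^k$, with $y\in\mathcal Y$, $z\in\calZ$ and $1\le x\le P$, is
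\begin{equation}\label{9.1}
\ll(PYZ)^{1/2}+P^\eps(YZ)^{(k+1)/(2k)}.
\end{equation}

\begin{lemma}
The estimate \eqref{9.1} implies \eqref{1.3}.
\end{lemma}

\begin{proof}
Let $R(y)$ count the representations $y=z+x^k$ with $z\in\calZ$ and $1\le x\le P$. Then $R(y)\le P$, and the integral in \eqref{1.3} equals $\sum_yR(y)^2$. For $1\le T\le P$, let $\mathcal Y$ be the set on which $T\le R(y)<2T$, and put $M=T^2Y/Z$. On bounding $TY$ by \eqref{9.1} and squaring, we find that $M\ll P+P^\eps(YZ)^{1/k}$. Also $TY\le PZ$, whence $MYZ\le(PZ)^2$. Thus either $M\ll P$, or $M^{k+1}\ll P^\eps(PZ)^2$. A dyadic summation over $T$ gives \eqref{1.3}.
\end{proof}

\end{document}
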